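# A sharp form of log-concavity for the Tutte polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berget, Eur, Spink and Tseng proved that a four-variable transform of the Tutte polynomial of a matroid is denormalized Lorentzian. We show that the matrices expressing this property still have at most one positive eigenvalue after two diagonal entries are increased by explicit amounts. The constants are optimal. As consequences, the coefficients of the characteristic polynomial of a matroid are ultra-log-concave, the $h$-vectors of broken circuit and independence complexes satisfy a sharp strengthening of log-concavity, and Mason's strongest inequality can be improved.

## 1. Introduction

Let $M$ be a matroid of rank $r$ and corank $c$ on a set $E$ of size $n+1$, with Tutte polynomial $T_M(X,Y)=\sum T_{ab}X^aY^b$. Put
$$
t_M=\frac{(y+z)^r(x+w)^c}{x+y}\,T_M\Big(\frac{x+y}{y+z},\frac{x+y}{x+w}\Big)
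=\sum_{a,b}T_{ab}(x+y)^{a+b-1}(y+z)^{r-a}(x+w)^{c-b}. \tag{1}
$$
This is a homogeneous polynomial of degree $n$ with nonnegative coefficients. Write $[m]p$ for the coefficient of a monomial $m$ in $p$. For $m=x^iy^jz^kw^l$ of degree $n-2$, define the symmetric $4\times4$ matrix $H=H(M,m)$ by
$$H_{uv}=[m\,uv]\,t_M\qquad(u,v\in\{x,y,z,w\}).$$

### Previous results

Berget, Eur, Spink and Tseng proved that the coefficients of $t_M$ form a log-concave unbroken array [BEST, Theorem B]. More strongly, $t_M$ is denormalized Lorentzian, so **each $H$ has at most one positive eigenvalue** [BEST, Theorem 9.13]. This contains the log-concavity of the characteristic polynomial [AHK] and of the $h$-vectors of the broken circuit and independence complexes [ADH].

Later work gave analogues for a different transform of $T_M$ [EHL] and for delta-matroids [EFLS]. Larson and Stapledon [LS], using a theorem of Larson and Partida, extended the underlying Hodge index theorem to Schur classes. We know of no improvement of the statement about $H$ itself.

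Sharper inequalities are known for two particular sequences. Neither follows from Theorem B, as [BEST] points out.

* The numbers of independent sets are ultra-log-concave, as Mason conjectured [ALOV, BH]. See [CP] for a refinement and [A+] for valuated and polynomial versions.
* For $c\ge2$, the $h$-vector of the independence complex satisfies [BST]
$$h_k^2-h_{k-1}h_{k+1}\ge\frac{(h_k-h_{k-1})(h_{k+1}-h_k)}{c-1}. \tag{2}$$

### New results

Write $s_+=\max(s,0)$.

**Theorem 1.** *For every matroid $M$ on $n+1\ge3$ elements and every monomial $m=x^iy^jz^kw^l$ of degree $n-2$, the matrix*
$$H+\operatorname{diag}\Big(0,\;0,\;\frac{(H_{zz}-H_{xz})_+}{k+1},\;\frac{(H_{ww}-H_{yw})_+}{l+1}\Big)$$
*has at most one positive eigenvalue. The factor $1/(k+1)$ cannot be increased for any $m$ with $i+l\ge2$, and $1/(l+1)$ cannot be increased for any $m$ with $j+k\ge2$.*

The added matrix is positive semidefinite, so this strengthens the statement from [BEST]. Section 6 shows that it is not a formal consequence of that statement.

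**Corollary 2.** *Fix $j,l\ge0$ and put $b_k=[x^{n-j-k-l}y^jz^kw^l]\,t_M$. For all $k\ge1$,*
$$b_k^2-b_{k-1}b_{k+1}\ \ge\ \frac{b_{k-1}\,(b_{k+1}-b_k)_+}{k}. \tag{3}$$
*In particular, (3) holds for the $h$-vectors of the broken circuit complex and of the independence complex of $M$.*

On the increasing part of the $h$-vector, (3) implies (2) and extends it to broken circuit complexes. We do not improve (2) on the decreasing part.

**Corollary 3.** *Let $f_0=1,f_1,\dots,f_r$ be either the absolute values of the coefficients of the characteristic polynomial of a loopless matroid, or the numbers of independent sets of each size in a matroid. For $0<j<r$,*
$$j\,f_j^2\ \ge\ (j+1)f_{j-1}f_{j+1}+f_{j-1}f_j. \tag{4}$$
*Consequently $f_j/\binom{|E|}{j}$ is log-concave.*

Thus the Heron–Rota–Welsh conjecture holds in ultra-log-concave form. We know of no earlier proof of this, even for chromatic polynomials of graphs. For independent sets, (4) says that the average number of one-element extensions of an independent $j$-set drops by at least $1$ when $j$ increases by $1$.

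### Method

We prove a stronger statement involving all divisor classes on the permutohedral variety, by deletion and contraction. The proof uses the results of [BEST] listed in Section 3, including their Lorentzian theorem. Lemma 4 is a variant of the criterion in [ALOV] for a sum of log-concave polynomials to be log-concave. The decomposition in Section 4 is analogous to the semi-small decomposition of [BHMPW].

## 2. Hyperbolic forms

Call a real quadratic form $F$ *hyperbolic* if it has at most one positive eigenvalue. We write $F(u,v)$ for its bilinear form. The following facts are elementary.

* A form that is nonpositive on a hyperplane is hyperbolic. So is a form bounded above by a hyperbolic form.
* Linear pullbacks of hyperbolic forms are hyperbolic. The converse holds for pullback by a surjection.
* If $F$ is hyperbolic and $F(u)>0$, then $F\le0$ on $u^\perp$. Hence every $v\in u^\perp$ with $F(v)\ge0$ lies in the radical of $F$.

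**Lemma 4 (gluing).** *Let $F,F'$ be hyperbolic forms on the same space. If some vector $v$ lies in the radical of $F+F'$ but not in the radical of $F$, then $F+F'$ is hyperbolic.*

*Proof.* This is clear if $F\le0$. Otherwise the nonempty open set $\{F>0\}$ contains a vector $u$ with $F(u,v)\ne0$. Let $p$ be the projection along $v$ onto the hyperplane $F(u,\cdot)=0$. Then $F+F'=(F+F')\circ p\le F'\circ p$. ∎

## 3. Tautological classes

Let $X_E$ be the permutohedral variety and $A_E$ its real Chow ring, with degree map $\int$. The space $A^1_E$ is spanned by the boundary divisors $D_S$, for $\emptyset\ne S\subsetneq E$. The divisors $D_S$ and $D_T$ are disjoint unless $S,T$ are comparable. For any $e\in E$,
$$\alpha=\sum_{S\ni e}D_S,\qquad\beta=\sum_{S\not\ni e}D_S .$$
Using the Chern polynomials of the tautological classes of [BEST], set
$$\eta_M=c(\mathcal S_M^\vee,z)\,c(\mathcal Q_M,w),\qquad
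\xi_M=\frac{\eta_M}{(1-\alpha x)(1-\beta y)}\in A_E[x,y,z,w].$$
Call $e$ *ordinary* if it is neither a loop nor a coloop. Let $\pi:X_E\to X_{E\setminus e}$ be the projection. We use the following results of [BEST].

**(F1)** (Theorem A.) $\int\xi_M=t_M$.

**(F2)** (Propositions 5.2 and 5.3, Corollary 5.4.) On $D_S\cong X_S\times X_{E\setminus S}$, the classes $\eta_M,\alpha,\beta$ restrict to $\eta_{M|S}\otimes\eta_{M/S}$, $1\otimes\alpha$ and $\beta\otimes1$.

**(F3)** (Proposition 5.13.) If $e$ is a loop or coloop, then $\eta_M=\pi^*\eta_{M\setminus e}$.

**(F4)** (Theorem 4.8.) If $e$ is ordinary, then $\pi_*\xi_M=(x+w)\xi_{M\setminus e}+(y+z)\xi_{M/e}$. Otherwise $\pi_*\xi_M=(x+y)\xi_{M\setminus e}$.

**(F5)** (Theorem 9.13.) For any finite lists of matroids $M_s,M'_s$ on $E$, the polynomial
$$p=\int\frac{\prod_s c(\mathcal S^\vee_{M_s},z_s)\prod_s c(\mathcal Q_{M'_s},w_s)}{(1-\alpha x)(1-\beta y)}$$
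is denormalized Lorentzian. In particular its coefficients are nonnegative. Moreover, for each monomial $m$ of degree $n-2$, the matrix $([m\,uv]p)_{u,v}$ indexed by the variables has at most one positive eigenvalue.

By (F1) and (F2), for $T\subsetneq S$ we have
$$
\begin{aligned}
\textstyle\int D_S\,\xi_M&=t_{M|S}(0,y,z,w)\,t_{M/S}(x,0,z,w),\\
\textstyle\int D_TD_S\,\xi_M&=t_{M|T}(0,y,z,w)\,t_{(M|S)/T}(0,0,z,w)\,t_{M/S}(x,0,z,w).
\end{aligned}\tag{5}
$$
Both polynomials have nonnegative coefficients.

### The statement to be proved

Inside $A_E[x,y,z^{\pm1},w^{\pm1}]$, consider the vector space
$$\mathcal V_E=A^1_E\oplus\mathbb Rz^{-1}\oplus\mathbb Rw^{-1}.$$
Let $\sigma(V)$ and $\tau(V)$ be the coefficients of $z^{-1}$ and $w^{-1}$ in $V\in\mathcal V_E$. For $m=x^iy^jz^kw^l$ of degree $n-2$, define
$$G_{M,m}(V)=[m]\int V^2\xi_M .$$
By (F1), the Gram matrix of $G_{M,m}$ on $(\alpha,\beta,z^{-1},w^{-1})$ is $H$. For a polynomial $p$, put
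$$\Phi_m(p)=\big([mz^2]p-[mxz]p\big)_+,\qquad\Psi_m(p)=\big([mw^2]p-[myw]p\big)_+,$$
$$N_m(p)=\frac{\Phi_m(p)}{k+1}\,\sigma^2+\frac{\Psi_m(p)}{l+1}\,\tau^2 .$$
These quadratic forms satisfy $N_m(p+p')\le N_m(p)+N_m(p')$.

**Theorem 5.** *The form $G_{M,m}+N_m(t_M)$ is hyperbolic on $\mathcal V_E$.*

Taking its Gram matrix on $(\alpha,\beta,z^{-1},w^{-1})$ gives the first assertion of Theorem 1.

The next lemma handles degenerate cases of the induction.

**Lemma 6.**

*(a) If $m'$ is a monomial, $u$ is a variable and $[m'u]t_M>0$, then $[m'x]t_M>0$ and $[m'y]t_M>0$.*

*(b) If $G_{M,m}(\alpha)=0$ or $G_{M,m}(\beta)=0$, then $G_{M,m}=0$ and $N_m(t_M)=0$.*

*Proof.* (a) The property holds for $1$ and $x+y$, and it is preserved by products of polynomials with nonnegative coefficients. Since $t_{M\oplus M'}=(x+y)t_Mt_{M'}$, we may assume that $M$ is connected and $|E|\ge2$.

Then $T_{10}>0$ by [Cr], and $T_{r0}=1$. The sequence $T_{a0}=[x^{a-1}z^{r-a}w^c]t_M$ has no internal zeros by [BEST, Theorem B]. So $T_{a0}>0$ for $1\le a\le r$. Dually, $T_{0b}>0$ for $1\le b\le c$.

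Consider a monomial $x^iy^jz^kw^l$ of degree $n$ with $k\le r$ and $l\le c$. If $j+k<r$, it occurs in the term $(a,b)=(r-j-k,0)$ of (1). Otherwise $i+l<c$, and it occurs in the term $(0,c-i-l)$. So the support of $t_M$ is given exactly by the conditions $k\le r$ and $l\le c$. This proves (a).

(b) Write $G=G_{M,m}$. By (a), $H=0$, so $N_m(t_M)=0$. For $v\in\{\alpha,\beta,z^{-1},w^{-1}\}$, the numbers $G(D_S,v)$ are nonnegative by (5), and their sum is $G(\alpha+\beta,v)=0$. So these four vectors lie in the radical.

Given $T\subsetneq S$, choose $e\in S\setminus T$. The sum $0=G(D_S,\beta)=\sum_{T'\not\ni e}G(D_S,D_{T'})$ has nonnegative terms by (5). Hence $G(D_S,D_T)=0$. Finally, $G(D_S,D_S)=G(D_S,\alpha+\beta)=0$. ∎

## 4. Deletion and contraction for quadratic forms

Assume $n\ge2$. Fix $e\in E$ and put $E'=E\setminus e$. On $X_{E'}$, write $d_S,\alpha',\beta'$ for the boundary divisors and the two distinguished classes. We omit $\pi^*$ from the notation. Set
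$$\xi_1=\xi_{M\setminus e},\quad \xi_2=\xi_{M/e},\quad t_1=t_{M\setminus e},\quad t_2=t_{M/e},\quad
\zeta=\frac{\eta_M}{(1-\alpha'x)(1-\beta'y)}.$$

The divisors $D_{E'}$ and $D_e=D_{\{e\}}$ are disjoint sections of $\pi$. For $\emptyset\ne S\subsetneq E'$ we have $d_S=D_S+D_{S\cup e}$. Hence
$$\alpha=\alpha'+D_{E'},\qquad\beta=\beta'+D_e.$$
Also $\alpha D_{E'}=\beta D_e=0$ by (F2). It follows that $(1-\alpha x)(1+xD_{E'})=1-\alpha'x$ and $(1-\beta y)(1+yD_e)=1-\beta'y$. Therefore
$$\xi_M=(1+xD_{E'}+yD_e)\,\zeta .$$

By (F2), $\zeta$ restricts to $\xi_1$ on $D_{E'}$ and to $\xi_2$ on $D_e$. Let $V_1,V_2\in\mathcal V_{E'}$ be the restrictions of $V\in\mathcal V_E$ to these two sections. Then
$$\int V^2\xi_M=\int V^2\zeta+x\int V_1^2\xi_1+y\int V_2^2\xi_2. \tag{6}$$
Comparison with (F4) also gives
$$\pi_*\zeta=\begin{cases}w\xi_1+z\xi_2&\text{if $e$ is ordinary,}\\0&\text{otherwise.}\end{cases}\tag{7}$$

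We now compute the first term of (6). Let $\mathcal A$ be the family of nonempty proper subsets of $E'$ whose closure in $M$ contains $e$. Let $\mathcal B$ consist of the other nonempty proper subsets of $E'$. Put
$$R_S=D_S\ \ (S\in\mathcal A),\qquad R_S=D_{S\cup e}\ \ (S\in\mathcal B),$$
$$\rho_1=D_{E'}+\sum_{S\in\mathcal A}R_S,\qquad\rho_2=D_e+\sum_{S\in\mathcal B}R_S.$$
The relation $\beta'+D_e=\beta=D_{E'}+\sum_{S\in\mathcal A\cup\mathcal B}D_S$ shows that $\rho_2-\rho_1$ is the pullback of
$$q=\sum_{S\in\mathcal B}d_S-\beta'=\alpha'-\sum_{S\in\mathcal A}d_S\ \in A^1_{E'}. \tag{8}$$
Thus every boundary divisor of $X_E$ is a linear combination of pulled-back classes, $\rho_2$, and the $R_S$. So every $V\in\mathcal V_E$ can be written as
$$V=U+\lambda\rho_2+\sum_S\lambda_SR_S\qquad(U\in\mathcal V_{E'},\ \ \lambda,\lambda_S\in\mathbb R).$$

**Lemma 7.** *We have $\pi_*(\rho_1\zeta)=\xi_1$, $\pi_*(\rho_2\zeta)=\xi_2$, $\rho_1^2=-q\rho_1$ and $\rho_2^2=q\rho_2$. For $V$ as above,*
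$$\int V^2\zeta=\int\Big(U^2\pi_*\zeta+(2\lambda U+\lambda^2q)\,\xi_2\Big)-\sum_{S\in\mathcal A}\lambda_S^2\int d_S\xi_1-\sum_{S\in\mathcal B}\lambda_S^2\int d_S\xi_2. \tag{9}$$

*Proof.* If $S\in\mathcal A$, then $e$ is a loop of $M/S$. If $S\in\mathcal B$, then $e$ is a coloop of $M|(S\cup e)$. So (F2) and (F3) give
$$D\zeta=D\xi_s\quad\text{for every component $D$ of $\rho_s$}\qquad(s=1,2).$$
Each $R_S$ maps onto the divisor $d_S$, so $\pi_*R_S=0$. This gives $\pi_*(\rho_s\zeta)=\xi_s$.

No member of $\mathcal A$ is contained in a member of $\mathcal B$. Hence each component of $\rho_1$ is disjoint from each component of $\rho_2$. Together with $\rho_2-\rho_1=q$, this gives the formulas for $\rho_s^2$. It also shows that $R_S\rho_2$ is $0$ or $qR_S$, so $\pi_*(R_S\rho_2)=0$.

For $S\ne T$, the intersection $R_S\cap R_T$ is either empty or of dimension $n-2$ with image in the $(n-3)$-dimensional stratum $d_S\cap d_T$. So $\pi_*(R_SR_T)=0$. Finally, $D_S\cap D_{S\cup e}$ maps isomorphically onto $d_S$, so
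$$\pi_*(R_S^2)=\pi_*(R_Sd_S-D_SD_{S\cup e})=-d_S .$$
Expanding $V^2\zeta$ and applying the projection formula gives (9). ∎

Suppose $e$ is ordinary. Pushing forward $(\rho_2-\rho_1)\zeta=q\zeta$ gives $\xi_2-\xi_1=q(w\xi_1+z\xi_2)$. We may therefore define
$$\Gamma=(1-qz)\,\xi_2=(1+qw)\,\xi_1. \tag{10}$$

**Lemma 8.** *Let $e$ be ordinary and let $m$ have degree $n-2$. The numbers $P_1=[mw]\int\Gamma$ and $P_2=[mz]\int\Gamma$ satisfy*
$$P_1\ge\Psi_m(wt_1),\qquad P_2\ge\Phi_m(zt_2).$$

*Proof.* Setting $x=y=w=0$ in (10) gives $(1-qz)\,c(\mathcal S^\vee_{M/e},z)=c(\mathcal S^\vee_{M\setminus e},z)$. Hence
$$\Gamma=\frac{c(\mathcal S^\vee_{M\setminus e},z)\,c(\mathcal Q_{M/e},w)}{(1-\alpha'x)(1-\beta'y)},$$
and $P_1,P_2\ge0$ by (F5). By (8) and (5),
$$P_2=[m]\int(z^{-1}-q)\xi_2\ \ge\ [m]\int(z^{-1}-\alpha')\xi_2=[mz]t_2-[mx]t_2,$$
$$P_1=[m]\int(w^{-1}+q)\xi_1\ \ge\ [m]\int(w^{-1}-\beta')\xi_1=[mw]t_1-[my]t_1.$$
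The positive parts of the right sides are $\Phi_m(zt_2)$ and $\Psi_m(wt_1)$. ∎

**Lemma 9.** *For every monomial $m=x^iy^jz^kw^l$ of degree $n-2$, the form $V\mapsto[m]\int V^2\zeta$ is hyperbolic on $\mathcal V_E$.*

*Proof.* For nonempty $I\subseteq E$, the pullback of $\alpha$ from $X_I$ is $\alpha_I=\alpha-\sum_{S\supseteq I}D_S$. It vanishes if $|I|=1$. By downward induction on $S$, the span of the $\alpha_I$ contains every $D_S$.

By [BEST, Example 3.10] and (F3), $(1-\alpha_Ix_I)^{-1}$ is the Chern polynomial of $\mathcal S^\vee$ for the matroid $U_{|I|-1,I}$ with coloops added. Likewise $(1-\beta'y')^{-1}$ is the Chern polynomial of $\mathcal Q$ for $U_{1,E'}$ with a loop added.

Apply (F5) to these factors for all $|I|\ge2$, together with the two factors of $\eta_M$, at the monomial $x_{E'}^i\,y'^j z^kw^l$. The resulting matrix is the Gram matrix of our form on a family containing $z^{-1}$, $w^{-1}$ and these $\alpha_I$. That family spans $\mathcal V_E$. ∎

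## 5. Proof of Theorem 5

We use induction on $n\ge2$. The induction hypothesis is invoked only for monomials $m/u$, where $u$ is a variable dividing $m$. So the argument also covers the base case $n=2$, $m=1$.

Fix $e$ and keep the notation of Section 4. Write $\Phi,\Psi,N$ for $\Phi_m,\Psi_m,N_m$. Define a form on $\mathcal V_E$ by
$$J(V)=[m]\int V^2\zeta+\begin{cases}N(wt_1)(V)+N(zt_2)(V)&\text{if $e$ is ordinary,}\\0&\text{otherwise.}\end{cases}$$

We first show that $J$ is hyperbolic. By (5), the two sums in (9) contribute nonpositively. If $e$ is a loop or coloop, then (7) and (9) show that $J\le0$ when $\lambda=0$, so $J$ is hyperbolic. In Steps 1–3 we assume that $e$ is ordinary.

### Step 1. Two hyperbolic forms

On $\mathcal V_{E'}\oplus\mathbb R$, define
$$
\begin{aligned}
F_1(W,b)&=[m]\int\big(wW^2\xi_1+2bW\Gamma+b^2q\Gamma\big)+N(wt_1)(W),\\
F_2(W,a)&=[m]\int\big(zW^2\xi_2-2aW\Gamma-a^2q\Gamma\big)+N(zt_2)(W).
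\end{aligned}
$$
We claim that both are hyperbolic.

Put $W'=W-a(z^{-1}-q)$, and write $\sigma=\sigma(W)$ and $\tau=\tau(W)$. Then $\sigma(W')=\sigma-a$ and $\tau(W')=\tau$. By (10) and Lemma 8,
$$
\begin{aligned}
F_2(W,a)&=[m]\int zW'^2\xi_2-P_2a^2+N(zt_2)(W)\\
&\le[m]\int zW'^2\xi_2+\Phi(zt_2)\Big(\frac{\sigma^2}{k+1}-a^2\Big)+\frac{\Psi(zt_2)}{l+1}\tau^2.
\end{aligned}\tag{11}
$$

Suppose $k\ge1$. The Cauchy–Schwarz inequality gives
$$\frac{\sigma^2}{k+1}-a^2\le\frac{(\sigma-a)^2}{k}.$$
Therefore $F_2(W,a)\le\big(G_{M/e,\,m/z}+N_{m/z}(t_2)\big)(W')$, and $F_2$ is hyperbolic by induction.

Suppose $k=0$. Then $\Psi(zt_2)=0$. On the hyperplane $a=\sigma$, the expression $zW'^2\xi_2$ contains only positive powers of $z$, so the right side of (11) vanishes. Again $F_2$ is hyperbolic.

For $F_1$, put $W'=W+b(w^{-1}+q)$. Then
$$F_1(W,b)=[m]\int wW'^2\xi_1-P_1b^2+N(wt_1)(W).$$
The same argument applies, using $P_1\ge\Psi(wt_1)$. If $l\ge1$, use $\tau^2/(l+1)-b^2\le(\tau+b)^2/l$ and induction for $(M\setminus e,\,m/w)$. If $l=0$, use the hyperplane $b=-\tau$.

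### Step 2. Gluing the two forms

On the space of triples $(U,\lambda,a)$, consider the hyperbolic forms
$$K_1=F_1(U,a+\lambda),\qquad K_2=F_2(U+\lambda q,a).$$
Expanding and using $\Gamma+qz\xi_2=\xi_2$ gives
$$K_1+K_2=[m]\int\Big(U^2(w\xi_1+z\xi_2)+(2\lambda U+\lambda^2q)\xi_2\Big)+N(wt_1)(U)+N(zt_2)(U).$$
By (7) and (9), $J\le K_1+K_2$. So $J$ is hyperbolic whenever $K_1+K_2$ is.

The sum is independent of $a$, so $v=(0,0,1)$ lies in its radical. Define the linear functional
$$\gamma(U)=[m]\int U\,\Gamma\qquad(U\in\mathcal V_{E'}).$$
Then $K_1(v,(U,0,0))=\gamma(U)$. If $\gamma\ne0$, Lemma 4 shows that $K_1+K_2$ is hyperbolic.

### Step 3. The case $\gamma=0$

If $K_1\le0$ or $K_2\le0$, then $K_1+K_2$ is hyperbolic. So assume that both take positive values. We will show that $N(wt_1)=N(zt_2)=0$. Then $J$ is hyperbolic by Lemma 9.

Since $\gamma=0$, the forms $F_1,F_2$ do not depend on their second arguments. If $k=0$, Step 1 would then give $F_2\le0$ everywhere. So $k\ge1$, and similarly $l\ge1$. Put
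$$G_1=G_{M\setminus e,\,m/w},\qquad G_2=G_{M/e,\,m/z}.$$
We have $F_1=G_1+N(wt_1)$ and $F_2=G_2+N(zt_2)$, and neither is zero. Lemma 6(b) therefore gives $G_1(\beta')>0$ and $G_2(\beta')>0$. Also $P_1=\gamma(w^{-1})=0$ and $P_2=\gamma(z^{-1})=0$. By Lemma 8,
$$\Psi(wt_1)=\Phi(zt_2)=0.$$

The form $B(V)=[m]\int z\beta'V^2\zeta=[my/z]\int V^2\zeta$ is hyperbolic by Lemma 9. Put $u=z^{-1}-\rho_2$. By (7), (10) and Lemma 7, for $U\in\mathcal V_{E'}$,
$$B(\rho_2,U)=G_2(\beta',U),\qquad B(u,U)=G_1(\beta',U),\qquad B(u,\rho_2)=\gamma(\beta')=0.$$
Since $u+\rho_2=z^{-1}$, it follows that
$$B(\rho_2)=G_2(\beta',z^{-1})\ge0,\qquad B(u)=G_1(\beta',z^{-1})\ge0.$$
If $B(u)>0$, then $\rho_2$ lies in the radical of $B$, by the third fact in Section 2. This contradicts $B(\rho_2,\beta')=G_2(\beta')>0$. Hence $G_1(\beta',z^{-1})=0$. Lemma 6(a) now gives $G_1(z^{-1})=0$, and therefore $\Phi(wt_1)=0$.

Similarly, take $B'(V)=[m]\int w\beta'V^2\zeta$ and $u'=w^{-1}-\rho_1$. Then
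$$B'(\rho_1,U)=G_1(\beta',U),\qquad B'(u',U)=G_2(\beta',U),\qquad B'(u',\rho_1)=0.$$
The same reasoning gives $G_2(w^{-1})=0$, and therefore $\Psi(zt_2)=0$.

Thus $J$ is hyperbolic in all cases.

### Step 4. Adding the two sections

Now $e$ is arbitrary. Put
$$J_x(V)=[m]\int xV_1^2\xi_1+N(xt_1)(V),\qquad J_y(V)=[m]\int yV_2^2\xi_2+N(yt_2)(V).$$
By (F4), $t_M=xt_1+yt_2+wt_1+zt_2$ if $e$ is ordinary, and $t_M=xt_1+yt_2$ otherwise. So (6) and the subadditivity of $N$ give
$$G_{M,m}+N(t_M)\le J+J_y+J_x. \tag{12}$$

We show that $J+J_y$ is hyperbolic. If $j=0$, then $J_y=0$ directly from the definitions. Suppose $j\ge1$. Then
$$J_y(V)=\big(G_{M/e,\,m/y}+N_{m/y}(t_2)\big)(V_2),$$
which is hyperbolic by induction. Since $D_e=\beta-\beta'$ restricts to $-\beta'$ on $D_e$,
$$J_y(D_e,V)=-[m]\int y\beta'V_2\xi_2=-[m]\int V_2\xi_2=-J(D_e,V).$$
So $D_e$ lies in the radical of $J+J_y$. If $J_y(D_e)=G_{M/e,\,m/y}(\beta')$ is nonzero, Lemma 4 applies. If it is zero, then $J_y=0$ by Lemma 6(b). In either case $J+J_y$ is hyperbolic.

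Finally we add $J_x$. If $i=0$, then $J_x=0$. If $i\ge1$, then $J_x$ is hyperbolic by induction. The class $D_{E'}$ restricts to $-\alpha'$ on $D_{E'}$ and to $0$ on $D_e$. Hence $J_x(D_{E'},V)=-J(D_{E'},V)$ and $J_y(D_{E'},V)=0$, so $D_{E'}$ lies in the radical of $J+J_y+J_x$. If $J_x(D_{E'})=G_{M\setminus e,\,m/x}(\alpha')$ is nonzero, Lemma 4 applies. Otherwise $J_x=0$ by Lemma 6(b).

The right side of (12) is therefore hyperbolic, and so is the left. ∎

## 6. Sharpness and consequences

### Optimality in Theorem 1

Given $m$ with $i+l\ge2$, take the uniform matroid of rank $r=j+k+3$ and corank $c=i+l$. It has $T_{r-p,0}=\binom{c+p-1}{p}$ for $0\le p<r$, and $T_{ab}=0$ for $a,b>0$. Modulo the ideal $(y,z)^r$, formula (1) gives
$$t_M(1,y,z,w)\equiv(1+w)^c(1+y)^{r-1}\Big(1-\frac{y+z}{1+y}\Big)^{-c}=\frac{(1+y)^n(1+w)^c}{(1-z)^c}.$$
So $H_{xx}>0$, and
$$\frac{H_{xz}}{H_{xx}}=\frac{c+k}{k+1},\qquad\frac{H_{zz}}{H_{xz}}=\frac{c+k+1}{k+2}>1.$$
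It follows that
$$H_{xz}^2=H_{xx}\Big(H_{zz}+\frac{H_{zz}-H_{xz}}{k+1}\Big).$$
Any larger factor would make the $(x,z)$ block positive definite. The claim about $1/(l+1)$ follows from the duality $t_{M^*}(x,y,z,w)=t_M(y,x,w,z)$. This completes the proof of Theorem 1. ∎

The Lorentzian property does not imply Theorem 1, even for polynomials with nonnegative coefficients in $x+y$, $y+z$ and $x+w$. For example, $(x+y)^2+3(x+y)(y+z)+7(y+z)^2$ has coefficient matrix
$$\begin{pmatrix}1&5&3\\5&11&17\\3&17&7\end{pmatrix}$$
in the variables $x,y,z$. It has one positive eigenvalue, because the Schur complement $\left(\begin{smallmatrix}-14&2\\2&-2\end{smallmatrix}\right)$ is negative definite. Our correction replaces $7$ by $11$ and makes the $(x,z)$ block positive definite.

### Proof of Corollary 2

If $b_{k+1}=0$, there is nothing to prove. Otherwise apply Theorem 1 to $m=x^{n-j-k-l-1}y^jz^{k-1}w^l$. The $(x,z)$ block is
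$$\begin{pmatrix}b_{k-1}&b_k\\b_k&b_{k+1}+(b_{k+1}-b_k)_+/k\end{pmatrix}.$$
It has nonnegative diagonal and is not positive definite, so its determinant is at most $0$. This is (3).

For $(j,l)=(0,c)$, formula (1) gives $b_k=[X^{r-k}]T_M(X,0)$. For $(j,l)=(0,0)$, it gives $b_k=[X^{r-k}]T_M(X,1)$. These are the two $h$-vectors. ∎

To compare with (2), note that (3) makes $k(h_k/h_{k-1}-1)$ nonincreasing as long as the terms are positive. Its first value is $h_1-1\le c-1$. Thus for $c\ge2$,
$$\frac{h_{k-1}}k\ge\frac{h_k-h_{k-1}}{c-1}.$$
Whenever $h_{k+1}>h_k$, the bound (3) is therefore at least as strong as (2). It is strictly stronger unless $h_s=\binom{c+s-1}{s}$ for all $s\le k$.

### Proof of Corollary 3

Put $a_{jk}=[x^{r-1-j-k}y^jz^kw^c]t_M$ and $\mu_j=a_{j0}$. By (1),
$$\sum_j\mu_jx^{r-1-j}=\frac{T_M(1+x,0)}{1+x}.$$
The coefficient of $w^c$ in $t_M$ is a polynomial in $x+y$ and $y+z$, so it is annihilated by $\partial_x-\partial_y+\partial_z$. Hence, for $j+k\le r-2$,
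$$(j+1)a_{j+1,k}=(r-1-j-k)\,a_{jk}+(k+1)a_{j,k+1}.$$

Fix $1\le j\le r-2$, and put $d=r-j$ and $b_k=a_{j-1,k}$. Then $\mu_{j-1}=b_0$, and
$$j\mu_j=d\,b_0+b_1,\qquad j\,a_{j1}=(d-1)b_1+2b_2,\qquad (j+1)\mu_{j+1}=(d-1)\mu_j+a_{j1}.$$
Consequently,
$$
\begin{aligned}
j\Big(j\mu_j^2-\mu_{j-1}\big((j+1)\mu_{j+1}+\mu_j\big)\Big)
&=(d\,b_0+b_1)^2-b_0\big(d^2b_0+(2d-1)b_1+2b_2\big)\\
&=b_1^2-b_0b_2-b_0(b_2-b_1).
\end{aligned}
$$
This is nonnegative by (3). So (4) holds for the coefficients $\mu_j$ of the reduced characteristic polynomial.

Apply this to the direct sum of $M$ and a coloop, which has rank $r+1$. Its numbers $\mu_j$ are the absolute coefficients of the characteristic polynomial of $M$. For independent sets, follow Lenz [Le] and apply it to the free coextension of $M$. This also has rank $r+1$, and its numbers $\mu_j$ count the independent $j$-sets of $M$ by a theorem of Brylawski [Br]. This proves (4) in both cases.

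All the $f_j$ are positive. Put $\varepsilon_j=(j+1)f_{j+1}/f_j$. Then (4) reads $\varepsilon_j\le\varepsilon_{j-1}-1$. Since $\varepsilon_0=f_1\le|E|$, we get $0<\varepsilon_j\le|E|-j$ for $j<r$. Therefore
$$\frac{j\,f_j^2}{(j+1)f_{j-1}f_{j+1}}=\frac{\varepsilon_{j-1}}{\varepsilon_j}\ge1+\frac1{\varepsilon_j}\ge1+\frac1{|E|-j},$$
which is the log-concavity of $f_j/\binom{|E|}{j}$. ∎
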